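\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title{Barcode Growth on the Sphere is Polynomial or Exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D40, 37B40, 37E30, 37J12}
\keywords{Floer homology, barcodes, topological entropy, periodic orbits, braids}

\begin{abstract}
We bound the Floer barcode of an arbitrary Hamiltonian diffeomorphism of the two-sphere in terms of its topological entropy $h$: the $k$th iterate has at most $C(k/\eps)^{c}e^{hk}$ bars longer than $\eps$, where $c$ is a universal constant. Hence the barcode grows either polynomially or exponentially. Polynomial growth, previously established under integrability assumptions, turns out to characterize zero entropy. The inequality is not asymptotic, so the barcode of a single iterate bounds the entropy from below. The proof shows that the barcode is controlled by the braid of polynomially many periodic orbits of polynomially bounded period.
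\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we study the growth of the Floer barcode of a Hamiltonian diffeomorphism $\varphi$ on scales finer than exponential. Let $\fb_\eps(\varphi^k)$ be the number of bars longer than $\eps$ in the barcode of the $k$th iterate. \c Cineli, Ginzburg and G\"urel proved that the exponential growth rate of this number is at most the topological entropy, and that on surfaces it tends to the entropy as $\eps\to0$; see \cite{CGG1}. At the other extreme, Barut and Ginzburg proved that $\fb_\eps(\varphi^k)=O(k^n)$ when $\varphi$ is generated by a convex, concave or real analytic function of the moment map of a closed toric manifold of dimension $2n$; see \cite{BG}. They attribute this to complete integrability, and they conjecture subexponential or slower growth for wider classes of integrable systems; see also \cite[Sec.\ 6.3]{CGGM}.

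For a general map of zero entropy, the best available bound has been $e^{o(k)}$. The upper bounds in \cite{CGG1,CGG2} pass through volume growth and Yomdin's theorem, which give no control over the subexponential factor. This leaves room for a whole range of intermediate growth rates.

We show that on the two-sphere these rates do not occur. For every Hamiltonian diffeomorphism, the subexponential factor is a polynomial of universal degree. Thus polynomial barcode growth does not require integrability: it is equivalent to the vanishing of entropy.

The proof starts from the fact that on a surface the Floer equation depends on the flow but not on the area form. Therefore other invariant measures also filter the Floer complex. We find a measure, carried by polynomially many periodic points, whose filtration is close to the action filtration. Once almost all of the area is moved into small disks around these points, the map can be replaced outside the disks by its Nielsen--Thurston representative at no cost to the barcode. The fixed points of that representative can be counted in terms of the entropy.

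Several ideas come from earlier work. The interpretation of action as an average winding number goes back to Fathi and to Gambaudo and Ghys \cite{GG}. Its relation to periodic orbits is studied in \cite{BHS}, and convex duality is applied to linking numbers in \cite{CDHR}. Differentiating spectral invariants to locate periodic orbits is Irie's method \cite{Ir}; see \cite{Pr} for surfaces. The closest precedent for our Proposition \ref{prop:dual} is the work of Hutchings \cite{Hu2}. He deforms a contact form along a surface bounded by closed orbits and estimates the change of spectral invariants by a symplectic embedding. We follow this strategy, but for signed combinations of arbitrarily many fixed points and with a period bound independent of their number. For the role of braids in Floer theory on surfaces, see \cite{AM,CG}.

The paper is organized as follows. In Section \ref{sec:results} we state and discuss the results. In Section \ref{sec:reduction} we reduce them to a statement about braids. Section \ref{sec:prelim} collects background on barcodes, spectral invariants and winding. The measure is constructed in Section \ref{sec:measure}, and the proof is completed in Section \ref{sec:proof}.

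\section{Main results}\label{sec:results}

\subsection{Barcode growth and topological entropy}
Throughout, $S^2$ is the round sphere with area form $\omega$ of total area one, and $H\colon S^1\times S^2\to\R$ is a $C^\infty$ Hamiltonian. We write $\varphi^t$ for its flow and $\varphi=\varphi_H$ for the time-one map, and we set
\[
\Lambda=1+\max_t\|H_t\|_{C^3}.
\]
Barcodes are taken over any fixed field, and logarithms are natural. The letter $C$ stands for positive \emph{universal} constants, which may change from line to line.

\begin{Theorem}\label{thm:main}
For every $H$ and every $0<\eps\le1$,
\begin{equation}\label{eq:main}
\fb_\eps(\varphi)\le C\Big((\Lambda/\eps)^{13}\,e^{\htop(\varphi)}+(\Lambda/\eps)^{37}\Big).
\end{equation}
In particular, for all $k\ge1$,
\begin{equation}\label{eq:iter}
\fb_\eps(\varphi^k)\le C\,(k\Lambda/\eps)^{37}\,e^{k\htop(\varphi)}.
\end{equation}
\end{Theorem}

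The exponential rate in \eqref{eq:iter} cannot be lowered. Indeed, by \cite[Thm.\ C]{CGG1},
\begin{equation}\label{eq:CGG}
\lim_{\eps\to0+}\limsup_{k\to\infty}\frac{\log\fb_\eps(\varphi^k)}{k}=\htop(\varphi).
\end{equation}
Together, \eqref{eq:iter} and \eqref{eq:CGG} give the following dichotomy.

\begin{Corollary}\label{cor:gap}
Every Hamiltonian diffeomorphism $\varphi$ of $S^2$ satisfies exactly one of the following:
\begin{itemize}
\item[(i)] $\htop(\varphi)=0$, and $\fb_\eps(\varphi^k)\le C(k\Lambda/\eps)^{37}$ for all $k\geq 1$ and $0<\eps\le1$;
\item[(ii)] $\htop(\varphi)>0$, and $\limsup_k k^{-1}\log\fb_\eps(\varphi^k)>0$ for all small $\eps>0$.
\end{itemize}
\end{Corollary}

In the terminology of \cite{BG}, the slow barcode entropy is finite if and only if the topological entropy is zero. Case (i) includes all autonomous Hamiltonians, however degenerate. It also includes all maps with a non-constant real analytic or Morse--Bott first integral, since positive entropy produces a horseshoe \cite{Ka} and a first integral is flat there. But it requires no first integral and no assumption on the periodic orbits.

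Since \eqref{eq:iter} holds for each $k$, the limits in \eqref{eq:CGG} can be replaced by a supremum. Thus positive entropy can always be certified by counting the bars of one iterate.

\begin{Corollary}\label{cor:sup}
With $C$ as in \eqref{eq:iter},
\[
\htop(\varphi)=\sup_{k\ge1,\ 0<\eps\le1}\ \frac1k\log\frac{\fb_\eps(\varphi^k)}{C(k\Lambda/\eps)^{37}}.
\]
\end{Corollary}

\subsection{Barcodes and braids}
Let $X\subset S^2$ be a finite $\varphi$-invariant set. Denote by $\lambda(X)$ the largest dilatation, per iterate, of a pseudo-Anosov component of the mapping class of $\varphi$ relative to $X$. If there is no such component, set $\lambda(X)=1$. It is standard that
\begin{equation}\label{eq:braid}
\log\lambda(X)\le\htop(\varphi);
\end{equation}
see, e.g., \cite{Bo}. Theorem \ref{thm:main} is a consequence of a more precise result.

\begin{Theorem}\label{thm:braid}
Assume that all periodic orbits of $\varphi$ are non-degenerate, and let $0<\eps\le1$. Then there are a positive integer $q\le C\Lambda/\eps$ and a union $X$ of at most $q^6$ periodic orbits, each of period at most $q^6$, such that
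\[
\fb_\eps(\varphi)\le C\big(q^{13}\lambda(X)+q^{37}\big).
\]
\end{Theorem}

In particular, if the number of long bars exceeds a fixed polynomial in $\Lambda/\eps$, then $\varphi$ has a braid with a pseudo-Anosov component and with polynomially many strands.

\subsection{Discussion: limitations and open questions}
We have not tried to optimize the exponents. It is natural to ask whether the growth in case (i) is always at most linear in $k$, as it is for the toric systems on $S^2$ treated in \cite{BG}.

Our results are proved only for the sphere. In higher genus the Nielsen--Thurston representative need not be Hamiltonian, so the last step of the proof would have to change. The analogue for four-dimensional Liouville domains would be a bound $\fb_\eps(s)\le\mathrm{const}\cdot(s/\eps)^ce^{hs}$. There the difficulty is that moving the area may destroy the contact condition. In higher dimensions we do not know whether intermediate growth occurs.

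\section{Proof of Theorem \ref{thm:main}}\label{sec:reduction}

We deduce Theorem \ref{thm:main} from Theorem \ref{thm:braid}. Topological entropy is upper semicontinuous in the $C^\infty$-topology \cite{Yo,Ne}, and barcodes are continuous in the Hamiltonian. Hence there is a $C^\infty$-small perturbation $\tilde\varphi$ of $\varphi$, with all periodic orbits non-degenerate, such that
\[
\htop(\tilde\varphi)\le\htop(\varphi)+1,\qquad \fb_\eps(\varphi)\le\fb_{\eps/2}(\tilde\varphi),
\]
and $\Lambda$ has grown by at most one. Theorem \ref{thm:braid} and \eqref{eq:braid}, applied to $\tilde\varphi$, give \eqref{eq:main}. For \eqref{eq:iter}, note that $\varphi^k$ is generated by $kH_{kt}$ and has entropy $k\htop(\varphi)$. \qed

Corollaries \ref{cor:gap} and \ref{cor:sup} follow at once from \eqref{eq:iter} and \eqref{eq:CGG}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hamiltonian structures}
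Set $Y=S^1\times S^2$, fibered over $S^1=\R/\Z$ with coordinate $t$. A \emph{Hamiltonian structure} is a closed two-form $\Omega$ on $Y$ which restricts to a positive area form of total area one on every fiber. Its kernel is spanned by a unique vector field $R$ with $dt(R)=1$. Hamiltonian structures form a convex set, and they are all cohomologous because $H^2(Y;\R)=\R$.

Our sign convention is $i_{X_H}\omega=dH$. Then $\Omega_H=\omega+d(H\,dt)$ has kernel $R=\p_t+X_H$. The action of a capped orbit is the area of the capping plus $\int H\,dt$.

\begin{Lemma}\label{lem:moser}
Let $\Omega^s=\Omega^0+s\,d\theta$, $0\le s\le s_0$, be Hamiltonian structures with kernels $R^s$. Then there are smooth families of Hamiltonians $H^s$ and of fiber-preserving diffeomorphisms $\Phi_s$, isotopic to the identity, such that
\[
\Phi_s^*\Omega^s=\Omega_{H^s},\qquad \p_sH^s=\theta(R^s)\circ\Phi_s.
\]
If $\theta(R^s)>0$, then $\big([0,s_0]\times Y,\ \Omega^s+ds\wedge\theta\big)$ is symplectomorphic to the region $\{H^0\le\sigma\le H^{s_0}\}$ in $(\R\times Y,\ \omega+d\sigma\wedge dt)$.
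\end{Lemma}

\begin{proof}
Suppose first that $\Omega^0=\Omega_{H^0}$. The form $\theta(R^s)\,dt-\theta$ vanishes on $R^s$, so it equals $i_{Z_s}\Omega^s$ for a unique vector field $Z_s$ tangent to the fibers. Let $\Phi_s$ be the flow of $Z_s$. The first assertion follows from Cartan's formula. The map $(s,x)\mapsto(s,\Phi_s(x))$ pulls $\Omega^s+ds\wedge\theta$ back to $\omega+d(H^s\,dt)$, where $d$ now includes the variable $s$. When $\p_sH^s>0$, we can use $\sigma=H^s$ as a coordinate. To reduce the general case to this one, apply the first assertion to the segment from $\omega$ to $\Omega^0$.
\end{proof}

\subsection{Barcodes}
Suppose that $\varphi$ has non-degenerate fixed points. The Floer complex $CF$ is generated by capped one-periodic orbits and filtered by action. Recapping translates its bars by integers, and $\fb_\eps(\varphi)$ counts the bars longer than $\eps$ up to these translations. Two of them are infinite. We use the following facts; see \cite{PS,UZ,CGG1}.
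\begin{itemize}
\item The number $\fb_\eps(\varphi)$ is a conjugacy invariant and is at most $\#\Fix(\varphi)$.
\item If $\max|H-H'|\le\delta$, then $\fb_{\eps+2\delta}(\varphi_H)\le\fb_\eps(\varphi_{H'})$. The definition extends to degenerate maps by approximation.
\item Every finite bar has length at most one. Indeed, the boundary depth is bounded by the spectral norm \cite{KS}, which on $S^2$ is bounded by the area \cite{EP}.
\end{itemize}
By Lemma \ref{lem:moser}, $\fb_\eps(\Omega)$ is defined for any Hamiltonian structure $\Omega$. The next lemma lets us change the area form while controlling the actions of only most of the orbits.

\begin{Lemma}\label{lem:two}
Let $\Omega^0$ and $\Omega^1=\Omega^0+d\theta$ be Hamiltonian structures with the same kernel and with non-degenerate one-periodic orbits. Let $0<\eps\le1$. Assume that $|\int_x\theta|\le\eps/12$ for all but $M$ of these orbits $x$, and that $|\int_x\theta|\le L$ for the rest. Then
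\[
\fb_\eps(\Omega^0)\le C\eps^{-1}\big(\fb_{\eps/7}(\Omega^1)+M(L+1)\big).
\]
\end{Lemma}

\begin{proof}
The Floer equation involves only the kernel $R$ and a family of complex structures on the fibers. Such a family is compatible with all positive area forms. Hence $\Omega^0$ and $\Omega^1$ have the same complex $CF$, with two filtrations. By Lemma \ref{lem:moser}, the two actions of a capped orbit $x$ differ by $\int_x\theta$. Let $CF_i^a$ be spanned by the generators whose $i$th action is less than $a$. The number of finite bars containing $[a,b]$ is
\[
N_i(a,b)=\dim\big(CF_i^a\cap\p CF\big)/\big(CF_i^a\cap\p CF_i^b\big).
\]

Set $\delta=\eps/12$ and $E=M(L+1)$. At most $E$ generators lie in $CF_0^a$ but not in $CF_1^{a+\delta}$, and at most $E$ lie in $CF_1^{b-\delta}$ but not in $CF_0^b$. Take a subspace of $CF_0^a\cap\p CF$ of dimension $N_0(a,b)$ which meets $\p CF_0^b$ trivially. It meets $CF_1^{a+\delta}$ in codimension at most $E$, and it meets $\p CF_1^{b-\delta}$ in dimension at most $E$. Therefore, when $b-a>2\delta$,
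\[
N_0(a,b)\le N_1(a+\delta,b-\delta)+2E.
\]

Divide $[0,1]$ into $\lceil2/\eps\rceil$ equal intervals $[a,b]$, each of length between $\eps/3$ and $\eps/2$. Every bar longer than $\eps$ has a translate containing one of them. For each such interval, $N_1(a+\delta,b-\delta)\le2\fb_{\eps/7}(\Omega^1)$, since finite bars have length at most one. Summing over the intervals proves the lemma.
\end{proof}

\subsection{Spectral invariants}
We use periodic Floer homology only through the following result of Edtmair and Hutchings \cite{EH}; for (a) and (b) see also \cite{CGHS}.

\begin{Theorem}\label{thm:PFH}
For every integer $P\ge1$ there is a real function $c_P$ of Hamiltonians on $S^2$ with the following properties.
\begin{itemize}
\item[(a)] $|c_P(H)-c_P(H')|\le P\max|H-H'|$.
\item[(b)] Modulo $\Z$, $c_P(H)$ is the sum of the actions of a collection of periodic orbits whose periods add up to $P$.
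\item[(c)] If $H<H'$ and a disjoint union $B$ of balls embeds symplectically in $\{H<\sigma<H'\}$, then for every integer $j\ge0$
\[
c_P(H')-c_P(H)\ge c^{\mathrm{ECH}}_{j(P+1)}(B)-j.
\]
\end{itemize}
\end{Theorem}

Here $c_P$ is the spectral invariant of a non-zero class of degree $P$, plus the integral of $H$ over the reference cycle. Part (c) is the ball packing lemma of \cite{EH}, combined with the fact that on the sphere $U^{P+1}$ is a recapping which lowers spectral invariants by one.

\begin{Corollary}\label{cor:orbit}
Let $q\ge2$ be an integer and let $H^s$, $0\le s\le s_0$, be a smooth increasing path. Assume that the region between $H^0$ and $H^{s_0}$ contains disjoint symplectic polydisks of total volume $v$, all of whose factors have area at least $q^{-4}/C$. Then some $H^s$ has a periodic orbit of period at most $q^6$ along which the average of $\p_sH^s$ is at least
\[
\big(v(1-C/q)-q^{-6}\big)/s_0.
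\]
\end{Corollary}

\begin{proof}
Set $P=q^6$ and $r=q^{-5}$. A polydisk with factors of areas $a$ and $b$ contains $\lfloor a/r\rfloor\lfloor b/r\rfloor$ disjoint open polydisks with both factors of area $r$. Each of these contains two disjoint balls of any capacity less than $r$; see \cite{Tr}. So the region contains $N$ disjoint balls of capacity arbitrarily close to $r$, where $Nr^2/2\ge v(1-C/q)$.

The $l$th ECH capacity of $N$ balls of capacity $r$ is at least $Nqr$ when $l\ge Nq(q+1)/2$; see \cite{Hu1}. Taking the least $j$ with $j(P+1)\ge Nq(q+1)/2$ in (c), we get
\[
c_P(H^{s_0})-c_P(H^0)\ge Nqr-\frac{Nq(q+1)}{2P}-1\ge Pv(1-C/q)-1.
\]

Now suppose that all the averages in question are less than a number $\mu$. By compactness, this remains true after a $C^\infty$-small perturbation of the path. By parametric transversality, as in \cite{Ir,Pr}, we can choose the perturbation so that for almost every $s$ all orbits of period at most $P$ are non-degenerate. At such an $s$ these orbits are finite in number and continue smoothly, and the derivative of the action of an orbit is the integral of $\p_sH^s$ along it. By (a) and (b), $c_P(H^s)$ is Lipschitz with derivative at most $P\mu$ almost everywhere. Letting the perturbation tend to zero, we obtain $c_P(H^{s_0})-c_P(H^0)\le P\mu s_0$. The two estimates imply the corollary.
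\end{proof}

\subsection{Winding}\label{sec:winding}
From now on we normalize $H_t$ to have zero mean, and we write $x_t=\varphi^t(x)$. In a stereographic coordinate $z$, set
\begin{equation}\label{eq:Theta}
\eta(z)=\frac{|z|^2}{1+|z|^2}\,\frac{d\arg z}{2\pi},\qquad
\Theta=\frac{d\arg(z-z')}{2\pi}-\eta(z)-\eta(z').
\end{equation}
Then $d\eta=\omega$. Up to a constant factor, $\Theta$ is $d^c$ of the logarithm of the chordal distance. Hence it is a rotation-invariant one-form on the whole complement of the diagonal in $S^2\times S^2$. For $x\ne y$, put
\[
\kappa_t(x,y)=\Theta_{(x,y)}\big(X_{H_t}(x),X_{H_t}(y)\big)-H_t(x)-H_t(y),
\]
and put $\kappa_t(x,x)=0$.

\begin{Lemma}\label{lem:kappa}
The function $\kappa_t$ is symmetric and $|\kappa_t|\le C\Lambda$. For fixed $x$, it is a $C\Lambda$-Lipschitz function of the polar coordinates of $y\neq x$ about $x$. Furthermore, $\int\kappa_t(x,\cdot)\,\omega=0$.
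\end{Lemma}

\begin{proof}
Write $V=X_{H_t}$. Near the diagonal, the only singular term of $\kappa_t$ is the imaginary part of $(V(z)-V(z'))/2\pi(z-z')$. The bounds follow from Taylor's formula, since $\|V\|_{C^2}\le C\Lambda$.

Let us average $\kappa_t(x,y)$ in $y$. The $x$-component of $\Theta$ averages to a rotation-invariant one-form on $S^2$, which is zero. The $y$-component is a one-form $\alpha$ with $d\alpha=\delta_x-\omega$ as currents. It contributes $\int\alpha(V)\,\omega=\int\alpha\wedge dH_t=H_t(x)$, which cancels the remaining terms.
\end{proof}

The \emph{strand} of $y\in S^2$ is the curve $t\mapsto(t,y_t)$. On its complement in $[0,1]\times S^2$, let $\beta_y$ be the pull-back of $\Theta$ under $(t,x)\mapsto(x,y_t)$, minus $(H_t(x)+H_t(y_t))\,dt$. Then
\[
d\beta_y=-\Omega_H,\qquad\beta_y(R)=\kappa_t(x,y_t),
\]
and $\beta_y$ has residue one along the strand. For a finitely supported invariant signed measure $\nu$, the form $\beta_\nu=\sum\nu(y)\beta_y$ descends to the complement of the strands in $Y$. Set
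\[
G_\nu(x)=\sum_y\nu(y)\int_0^1\kappa_t(x_t,y_t)\,dt.
\]
If $x$ is a fixed point outside the support of $\nu$, then $G_\nu(x)$ is the integral of $\beta_\nu$ over its orbit. We will see that, for a probability measure $\nu$, this is the change in the action of $x$ when the area is replaced by $\nu$. For a periodic orbit $p$, we write $G_p$ when $\nu$ is the uniform probability measure on $p$.

\section{Replacing the area by periodic orbits}\label{sec:measure}

In this section all periodic orbits of $\varphi$ are non-degenerate, and $q\ge2$ is an integer. Our goal is the following.

\begin{Proposition}\label{prop:measure}
There is an invariant probability measure $\nu$, carried by at most $q^6$ periodic orbits of period at most $q^6$, such that $|G_\nu(x)|\le C\Lambda/q$ for all but at most $q$ fixed points $x$.
\end{Proposition}

We first prove a dual statement. Allowing $q$ exceptional fixed points corresponds, under duality, to testing only against measures with small atoms. This makes the self-linking of orbits negligible.

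\begin{Proposition}\label{prop:dual}
Let $m\colon\Fix(\varphi)\to\R$ satisfy $\sum|m(y)|\le1$ and $\max|m(y)|\le1/q$. Then there is a periodic orbit $p$ of period at most $q^6$ with
\[
\sum_ym(y)\,G_p(y)\ge-C\Lambda/q.
\]
\end{Proposition}

\subsection{Proof of Proposition \ref{prop:dual}}
Since $|G_p|\le C\Lambda$, we may assume that $q$ is large. Define a function on $Y$ by
\[
\Gamma(t,x)=\sum_ym(y)\,\kappa_t(x,y_t).
\]
By the symmetry of $\kappa_t$, the sum in the proposition is the average of $\Gamma$ along $p$. The function $\Gamma$ has zero mean on each fiber. It is continuous except along the strands of the fixed points, where its local oscillation is at most $C\Lambda/q$.

\smallskip\noindent\emph{Step 1: Adding area along the strands.}
For each fixed point $y$, choose a smooth loop of rotations of $S^2$, of speed at most $C\Lambda$, carrying the origin along $y_t$. (Use parallel transport, corrected by at most half a turn.) Let $z$ be the stereographic coordinate moved by this loop. In the coordinates $(t,z)$ near the strand,
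\[
R=\p_t+O(\Lambda|z|),\qquad\beta_y=\frac{d\arg z}{2\pi}-\eta(z)+f\,dt,
\]
where $f$ is smooth and $|f|\le C\Lambda$. Here we used the invariance of $\Theta$.

Let $\chi$ be a non-decreasing function equal to $0$ near $0$ and to $1$ near $[1,\infty)$. For small $\rho>0$, set
\[
\beta_y^\rho=\beta_y-\big(1-\chi(|z|/\rho)\big)\frac{d\arg z}{2\pi}.
\]
This form is smooth on $Y$, and $d\beta_y^\rho=\tau_y-\Omega_H$. The form $\tau_y$ is supported in the tube $|z|\le\rho$, is non-negative on the fibers, and vanishes on $\p_t$. We take $\rho$ so small that the tubes are disjoint.

Write $m=m_+-m_-$ with $m_\pm\ge0$ and $|m|=m_++m_-$. For $0\le s\le1/q$, set
\[
\Omega^s=\Omega_H+q^{-1}d\beta^\rho_{m_-}+s\,d\beta^\rho_m=\Big(1-\sum\mu_y\Big)\Omega_H+\sum\mu_y\tau_y.
\]
Here $\mu_y=(1/q-s)\,m_-(y)+s\,m_+(y)\ge0$ and $\sum\mu_y\le1/q$. Thus $\Omega^s$ is a Hamiltonian structure, and $\Omega^s\ge(1-1/q)\,\omega$ on the fibers.

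The kernel $R^s$ equals $R$ outside the tubes. In a tube it is a convex combination of $R$ and $\p_t$. Hence $R^s\to R$ uniformly as $\rho\to0$, and $|\beta_y^\rho(R^s)|\le C\Lambda$ in the tube of $y$. In that tube, the terms of $\beta_m^\rho(R^s)$ coming from the other strands converge to the corresponding terms of $\Gamma$. Since $|m(y)|\le1/q$, for small $\rho$ we have
\begin{equation}\label{eq:pointwise}
|\beta_m^\rho(R^s)-\Gamma|\le C\Lambda/q\quad\text{on $Y$, for all $s$.}
\end{equation}

\smallskip\noindent\emph{Step 2: Choosing disks.}
Divide $S^1$ into $\lceil\Lambda\rceil$ equal intervals, and let $\Delta$ be their length. Over each interval the flow of $R$ is bi-Lipschitz with a universal constant. Fix one interval $[t_0,t_0+\Delta]$, and use the strands to regard $|m|$ as a measure on the fiber over $t_0$.

In this fiber choose disjoint closed convex disks, of diameter at most $q^{-2}$, of area at least $q^{-4}/C$ and of total area at least $1-1/q$, whose boundaries miss the strands. For instance, shrink and round off the triangles of a geodesic triangulation with bounded shapes. Call a disk \emph{good} if it contains a point $x$ with $|m|(B(x,1/q))\le1/q$. The integral of $|m|(B(x,1/q))$ over $x\in S^2$ is at most $Cq^{-2}$. By Markov's inequality, the good disks have total area at least $1-C/q$.

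Let $\ell(x)$ be the integral of $\Gamma$ over the orbit of $R$ of duration $\Delta$ starting at $(t_0,x)$. Then $|\ell|\le C\Lambda\Delta$ and $\int\ell\,\omega=0$. For every good disk $D$,
\begin{equation}\label{eq:good}
\int_{\p D}|\beta_m|\le C/q,\qquad\max_D\ell-\min_D\ell\le C\Lambda\Delta/q,
\end{equation}
where in the first integral $\beta_m$ is restricted to the curve $\p D$. Indeed, the strands within distance $1/2q$ of $D$ have total weight at most $1/q$. Per unit weight, they contribute at most $C$ and $C\Lambda\Delta$ to the two quantities, because the angle varies boundedly along a convex curve and $|\kappa_t|\le C\Lambda$. For the other strands, both contributions are smaller by a factor of order $q^{-2}/q^{-1}$, by \eqref{eq:Theta} and Lemma \ref{lem:kappa}.

By \eqref{eq:good}, there is a function $u_D$ on the fiber, with $|u_D|\le C/q$, such that $(\beta_m+du_D)|_{\p D}$ is a constant multiple of the length form. We support it in a thin annulus around $\p D$, disjoint from the strands and from the other such annuli. Extend $u_D$ to be constant along $R$, and multiply it by a cut-off in $t$ which equals one at $t_0$ and is supported within $\Delta/2$ of $t_0$. Let $u$ be the sum of these functions over all intervals and all good disks. It is independent of $\rho$ and vanishes near the strands. Hence, for small $\rho$,
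\begin{equation}\label{eq:gauge}
|du(R^s)|=|du(R)|\le C\Lambda/q.
\end{equation}

Now set
\[
\theta=K\,dt+\beta_m^\rho+du,
\]
where $K$ is a universal multiple of $\Lambda$ so large that $\theta(R^s)\ge K/2$. Then $\Omega^s=\Omega^0+s\,d\theta$. By Lemma \ref{lem:moser}, the manifold $W=[0,1/q]\times Y$ with the form $\varpi=\Omega^s+ds\wedge\theta$ is the region swept out by an increasing path of Hamiltonians $H^s$.

\smallskip\noindent\emph{Step 3: Filling $W$ by polydisks.}
Let $D$ be a good disk. On $[0,1/q]\times D$, the kernel of $\varpi$ is spanned by $\p_s+Z$, where $i_Z\Omega^s=-\theta$ on $D$. By construction, $\theta|_{\p D}$ does not change sign. If it is non-negative, then $Z$ does not point outward along $\p D$, and we flow along the kernel forward from $s=0$. Otherwise we flow backward from $s=1/q$. In both cases we obtain an embedding $j$ of $[0,1/q]\times D$ into itself which preserves $s$. The form $j^*\varpi$ is pulled back from an area form on $D$ of total area at least $(1-1/q)\,\omega(D)$.

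Let $\ell_D$ be the infimum, over all $s$, of the integrals of $\theta$ along the orbits of $R^s$ of duration $\Delta$ starting in $D$. Then $\ell_D\ge K\Delta/2$. As $\rho\to0$, these orbits converge to orbits of $R$. So by \eqref{eq:pointwise}, \eqref{eq:good} and \eqref{eq:gauge}, for small $\rho$,
\begin{equation}\label{eq:length}
\ell_D\ge K\Delta+\frac1{\omega(D)}\int_D\ell\,\omega-C\Lambda\Delta/q.
\end{equation}

The vector field $R^s/\theta(R^s)$ contracts with $\varpi$ to $-ds$. Flowing the image of $j$ along it for times $\sigma\in(0,\ell_D)$, we obtain an embedding under which $\varpi$ pulls back to $j^*\varpi+ds\wedge d\sigma$. Thus $W$ contains an open polydisk whose factors have areas $(1-1/q)\,\omega(D)$ and $\ell_D/q$. Both areas are at least $q^{-4}/C$.

These polydisks are disjoint. Those from different time intervals lie over disjoint subsets of $S^1$. Those from the same interval are swept out, for each $s$, by one flow starting from disjoint disks. Since $\int\ell\,\omega=0$ and the good disks have total area at least $1-C/q$, summing \eqref{eq:length} shows that the total volume is
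\[
v\ge q^{-1}(K-C\Lambda/q).
\]

\smallskip\noindent\emph{Step 4: Finding the orbit.}
Apply Corollary \ref{cor:orbit} with $s_0=1/q$. For every small $\rho$, some $R^s$ has a closed orbit of period at most $q^6$ along which the average of $\theta(R^s)$ is at least $K-C\Lambda/q$. The exact term $du$ does not contribute. So by \eqref{eq:pointwise} the average of $\Gamma$ along this orbit is at least $-C\Lambda/q$.

As $\rho\to0$, a subsequence of these orbits converges to a cover of a periodic orbit $p$ of $\varphi$, of period at most $q^6$. The local oscillation of $\Gamma$ is at most $C\Lambda/q$ everywhere. Hence the average of $\Gamma$ along $p$ is at least $-C\Lambda/q$. \qed

\subsection{Proof of Proposition \ref{prop:measure}}
There are finitely many orbits of period at most $q^6$. The functions $m$ allowed in Proposition \ref{prop:dual} form a compact convex set, symmetric about the origin. By the minimax theorem, some convex combination $\nu_0$ of the uniform measures on these orbits satisfies
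\[
\Big|\sum_ym(y)\,G_{\nu_0}(y)\Big|\le C\Lambda/q
\]
for all such $m$. Take $m=\pm1/q$ on any $q$ fixed points, with the signs of $G_{\nu_0}$. We conclude that $|G_{\nu_0}|\le C\Lambda/q$ at all but at most $q$ fixed points.

It remains to reduce the number of orbits. Draw $N=q^6$ orbits independently, with probabilities given by their weights in $\nu_0$. Let $\nu$ be the average of their uniform measures. Then
\begin{equation}\label{eq:sample}
\sup_x|G_\nu(x)-G_{\nu_0}(x)|\le\int_0^1\sup_z\Big|\int\kappa_t(z,\cdot)\,d\big(\varphi^t_*\nu-\varphi^t_*\nu_0\big)\Big|\,dt.
\end{equation}

Fix $t$, and put $\mu=\varphi^t_*\nu_0$. By Jensen's inequality, the expectation of the integrand does not decrease if we replace each orbit by a random point on it. This replaces $\varphi^t_*\nu$ by the empirical measure $\mu_N$ of $N$ independent points with law $\mu$. By Lemma \ref{lem:kappa}, $\kappa_t(z,\cdot)$ is uniformly within $C\Lambda/q$ of a step function bounded by $C\Lambda$. The steps are $Cq^2$ boxes in polar coordinates about $z$, together with the two poles. Polar boxes with arbitrary centers, and points, form a class of finite Vapnik--Chervonenkis dimension. Therefore the supremum of $|\mu_N-\mu|$ over this class has expectation at most $C/\sqrt N$, for any law $\mu$; see, e.g., \cite[Sec.\ 8.3]{Ve}.

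So the expectation of the right hand side of \eqref{eq:sample} is at most
\[
C\Lambda\big(1/q+q^2/\sqrt N\big)\le C\Lambda/q.
\]
Some sample achieves this bound, and it gives the required $\nu$. \qed

\section{Proof of Theorem \ref{thm:braid}}\label{sec:proof}

Take $q=\lceil C\Lambda/\eps\rceil$, with $C$ so large that the bound in Proposition \ref{prop:measure} is at most $\eps/24$. Let $\nu$ be the resulting measure and $X$ its support. Set $n=\#X$, so that $n\le q^{12}$.

\subsection{Invariant disks}
We first make room for the area near $X$.

\begin{Lemma}\label{lem:local}
There is an arbitrarily $C^0$-small perturbation $H'$ of $H$, supported arbitrarily near the strands of $X$ and keeping them as orbits, such that $\varphi'=\varphi_{H'}$ has the following properties.
\begin{itemize}
\item[(a)] It permutes disjoint disks centered at the points of $X$, acting by rotations in Darboux coordinates.
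\item[(b)] Its fixed points are non-degenerate. They are the fixed points of $\varphi$ and at most two new ones near each fixed point $y\in X$.
\item[(c)] For such a $y$, the rotation number of its disk and the winding numbers of the new orbits around its strand are within $C$ of the rotation number of the linearized flow of $H$.
\end{itemize}
\end{Lemma}

\begin{proof}
Each modification below is supported in an arbitrarily small disk, and by rescaling it is generated by an arbitrarily $C^0$-small Hamiltonian. Near a point of period greater than one, we can give $\varphi$ any area-preserving germ without creating fixed points.

Let $y\in X$ be fixed, with derivative $A$. A $C^1$-small local perturbation makes the map equal, near $y$, to any linear symplectic map close to $A$. It creates no fixed points, because $\det(I-A)\ne0$. Repeating this in smaller and smaller disks, we can move $A$ along any path in $\mathrm{Sp}(2)$ which avoids the eigenvalue one. Along such a path the rotation number changes by less than one.

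If $\det(I-A)>0$, move $A$ to an irrational rotation. If $\det(I-A)<0$, move $A$ to the time-one map of a small indefinite quadratic Hamiltonian. Then replace this Hamiltonian near $y$ by a $C^2$-small Morse function which has two saddles and a radial minimum at $y$, and is quadratic near $y$. Its time-one map has no fixed points other than the critical points.
\end{proof}

Choose $H'$ so that $\fb_\eps(\varphi)\le\fb_{\eps/2}(\varphi')$. Write $\Omega=\Omega_{H'}$, and let $\mathcal D$ be the union of the disks.

\subsection{The Nielsen--Thurston representative}

\begin{Lemma}\label{lem:model}
There is a diffeomorphism $\psi$, isotopic to $\varphi'$ relative to $\mathcal D$, which preserves a smooth area form, has only non-degenerate fixed points, and satisfies
\[
\#\Fix(\psi)\le C\big(n\lambda(X)+\Lambda n^3\big).
\]
\end{Lemma}

\begin{proof}
Let $S$ be the closure of $S^2\setminus\mathcal D$. The Nielsen--Thurston decomposition cuts $S$ along $O(n)$ annuli, including collars of the boundary, into periodic and pseudo-Anosov pieces. We take for $\psi$ the smooth area-preserving standard form of this mapping class, with its fixed points made non-degenerate; see \cite[Secs.\ 3, 4]{CC}. In the collars we interpolate by twist maps to the given rotations. Only the pieces and annuli preserved by $\psi$ contain fixed points, and in the standard form their numbers are as follows.
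\begin{itemize}
\item A periodic piece with $n'$ boundary circles contains $O(n')$ fixed points.
\item A pseudo-Anosov piece with $n'$ boundary circles contains the regular fixed points of the pseudo-Anosov map, and $O(n')$ others near the singularities and the boundary.
\item An annulus whose ends are exchanged contains $O(1)$ fixed points. An annulus whose ends are preserved contains $O(1+|T|)$. Here the \emph{twist} $T$ is the difference between the translation numbers of a lift on the two ends.
\end{itemize}
The numbers $n'$ add up to $O(n)$, and $\mathcal D$ contains at most $n$ fixed points. So two estimates remain.

\smallskip\noindent\emph{A pseudo-Anosov piece has at most $Cn'\lambda(X)$ regular fixed points.}
Collapse its boundary circles to points, and pass to the branched double cover which orients the invariant foliations. The first Betti number of the cover and the total number of prongs at singularities are $O(n')$. Every regular fixed point lifts to fixed points of one of the two lifts of the map. Each lift has homological spectral radius at most $\lambda(X)$, so its Lefschetz number is $O(n'\lambda(X))$. Its regular fixed points all have index $-1$ if it preserves the orientations of the foliations, and all have index $+1$ if it reverses them. The singular points contribute $O(n')$ to the Lefschetz number. This proves the estimate.

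\smallskip\noindent\emph{Every twist satisfies $|T|\le C\Lambda n^2$.}
Project stereographically from a point $p_\infty$ missed by the trajectories of $X$. By \eqref{eq:Theta} and Lemma \ref{lem:kappa}, for $x,y\in X$ the total variation of $\arg(x_t-y_t)$ is at most
\[
C\Lambda\int_0^1\Big(\frac1{\operatorname{dist}(x_t,p_\infty)}+\frac1{\operatorname{dist}(y_t,p_\infty)}\Big)dt.
\]
Letting $x\to y$ and using Lemma \ref{lem:local}(c), we get the same bound for the rotation of a fixed disk in this chart. The average of the bound over $p_\infty$ is at most $C\Lambda$. Order the strands by a linear function on the plane. By Crofton's formula, the average number of exchanges of two strands is proportional to the total variation of their angle.

Hence, for some $p_\infty$ and some linear function, the mapping class of $\varphi'$ is a product of $L\le C\Lambda n^2$ standard generators. These are the half-twists of consecutive disks and the rotations of a disk by at most one turn. We may ignore the rotations of disks which are not fixed, since they do not affect $T$.

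If $n\le2$, this bounds $T$ directly. Otherwise, let $\mathbf a_0$ be the chain of arcs joining consecutive disks. It meets the core of every annulus. The partial products of the generators give chains $\mathbf a_0,\dots,\mathbf a_L=\psi(\mathbf a_0)$, up to isotopy, such that any two arcs in consecutive chains intersect $O(1)$ times. Pass to the cover of $S$ associated with the annulus, as in \cite[Sec.\ 2.4]{MM}. Each chain has lifted arcs joining the two ends of this cover. Algebraic intersection numbers of such arcs are additive up to a bounded error, and they are $O(1)$ for consecutive chains. Thus lifts of $\mathbf a_0$ and $\psi^j(\mathbf a_0)$ have intersection number $O(jL)$. This number is also $\pm jT$, up to an error bounded in $j$. Therefore $|T|\le CL$.
\end{proof}

\subsection{Moving the area}
Choose a $\varphi'$-invariant non-negative two-form on $S^2$, supported in the interior of $\mathcal D$, with mass $\nu(y)$ on the disk around $y$. Its suspension is a closed two-form $\tau$ on $Y$ which vanishes on the kernel of $\Omega$. The two forms are cohomologous, so $\tau-\Omega=d\theta$ for some $\theta$.

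Let $U$ be a thin tubular neighborhood of the strands of $X$. We may assume that it contains the supports of $H'-H$ and $\tau$ and the new one-periodic orbits, but no old one-periodic orbit outside $X$. On $Y\setminus U$ the form $\theta-\beta_\nu$ is closed. By Stokes' formula, its meridional periods vanish. So after adding a multiple of $dt$ to $\theta$, we may assume that it is exact there. Then
\[
\int_x\theta=G_\nu(x)\quad\text{for every fixed point $x\notin X$ of $\varphi$.}
\]
This is at most $C\Lambda$ in absolute value, and it is at most $\eps/24$ in absolute value with at most $q$ exceptions.

There are at most $3q^6$ other one-periodic orbits $x$ of $\varphi'$, each near a fixed point $y\in X$. Apply Stokes' formula to an annulus in $U$ joining $x$ to a longitude of $\p U$, taken in the coordinates of Step 1 in Section \ref{sec:measure}. The integral of $\beta_\nu$ over this longitude is $O(\Lambda)$. Up to a small error, the annulus contributes $\nu(y)$ times the winding number of $x$, or $\nu(y)$ times the rotation number of the disk if $x=y$. By Lemma \ref{lem:local}(c), it follows that $|\int_x\theta|\le C\Lambda$.

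For $0<a<1$, the form
\[
\Omega_a=a\,\Omega+(1-a)\tau=\Omega+(1-a)\,d\theta
\]
is a Hamiltonian structure with the same kernel as $\Omega$. Lemma \ref{lem:two}, with $\eps/2$ in place of $\eps$, gives
\begin{equation}\label{eq:moved}
\fb_\eps(\varphi)\le\fb_{\eps/2}(\Omega)\le C\eps^{-1}\big(\fb_{\eps/14}(\Omega_a)+\Lambda q^6\big)
\end{equation}
for every such $a$.

Now let $\psi$ be as in Lemma \ref{lem:model}. It is isotopic to $\varphi'$ relative to $\mathcal D$ and preserves an area form. Hence it is the return map of a Hamiltonian structure $\Omega'$ on $Y$ whose kernel agrees with that of $\Omega$ on the suspension of $\mathcal D$. Write $\Omega'-\Omega=d\theta'$, and consider the path
\[
\Omega_a+s\,a\,d\theta'=a\big((1-s)\Omega+s\Omega'\big)+(1-a)\tau,\qquad0\le s\le1.
\]
On the support of $\tau$, the kernel $R$ of $\Omega$ is annihilated by all three forms. Therefore the kernel $R^s$ of this path \emph{does not depend on $a$}. By Lemma \ref{lem:moser}, the ends of the path are represented by Hamiltonians at uniform distance at most $a\max|\theta'(R^s)|$. This tends to zero with $a$. The return map at $s=1$ is $\psi$. So for small $a$,
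\[
\fb_{\eps/14}(\Omega_a)\le\#\Fix(\psi)\le C\big(q^{12}\lambda(X)+\Lambda q^{36}\big).
\]
Substituting this into \eqref{eq:moved} and using $1/\eps\le\Lambda/\eps\le q$, we obtain
\[
\fb_\eps(\varphi)\le C\big(q^{13}\lambda(X)+q^{37}\big).
\]
This completes the proof of Theorem \ref{thm:braid}. \qed

\end{document}
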